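\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}

\title{A short proof of the sharp square function estimate for the moment curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of the Guth--Maldague square function
estimate for the moment curve in $\R^n$, in the full range
$2\le p\le \frac{n(n+1)}2+1$. It is an induction on dimension that applies the
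high-low method to sums of $s$th powers, $1<s\le 2$, and it proves sharp
decoupling for the moment curve along the way.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g_n(t)=(t,t^2,\ldots,t^n)$ for $0\le t\le 1$. A square function estimate
for $\g_n$ bounds a sum of functions, each with Fourier support near a short
arc, by their pointwise $\ell^2$ sum. For the parabola the sharp estimate, in
$L^4$, is due to Fefferman and C\'ordoba \cite{Fef,Cor}, and counting arguments
extend to even exponents up to $2n$ in $\R^n$ \cite{GGPRY}. The sharp range was
reached by Maldague \cite{Mal} for $n=3$, using the work of Guth, Wang, and Zhang
on the cone \cite{GWZ}, and by Guth and Maldague \cite{GM} for every $n$. Recent
refinements such as \cite{JO} take their theorem as an input.

This paper gives a shorter proof. It uses no Taylor cones, no square function
estimate for any cone, no pruning of wave packets, and no pigeonholing. Beyond
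elementary Fourier analysis, the only result we quote is the Riesz--Thorin
theorem.

For $\de\in\{1,\frac12,\frac14,\ldots\}$, let $\I(\de)$ be the set of closed
dyadic subintervals of $[0,1]$ of length $\de$. The letters $\theta,\tau,I,J$
always denote dyadic intervals, and $t_I$ is the left endpoint of $I$. The block
over $I$ is
\[
\M^n(I)=\Big\{\g_n(t)+\sum_{j=1}^n\lambda_j\g_n^{(j)}(t):\ t\in I,\
|\lambda_j|\le |I|^j\Big\}.
\]
A \emph{$\de$-family} is a collection of Schwartz functions
$f_\theta:\R^n\to\mathbb C$, $\theta\in\I(\de)$, with
$\supp\widehat{f_\theta}\subset\M^n(\theta)$. Given one, we write
\[
f_I=\sum_{\theta\subset I}f_\theta,\qquad f=f_{[0,1]},\qquad
Sf=\Big(\sum_\theta|f_\theta|^2\Big)^{1/2}.
\]
Set $D_n=\frac{n(n+1)}2$ and $p_n=D_n+1$.

\begin{theorem}\label{main}
For every $n\ge1$ and $\e>0$ there is a constant $C_\e$ such that
\[
\|f\|_{p}\le C_\e\de^{-\e}\|Sf\|_{p}
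\]
for all $2\le p\le p_n$, all $\de$, and all $\de$-families in $\R^n$.
\end{theorem}

With $\de=R^{-1/n}$, this is \cite[Theorem 1]{GM}. The statement that we carry
from one dimension to the next is a decoupling inequality.

\begin{theorem}\label{dec}
Let $n\ge1$ and $2D_n\le p<\infty$, and define $b\in(1,2]$ by $p/b=p-D_n$. For
every $\e>0$ there is a constant $C_{p,\e}$ such that all $\de$-families in
$\R^n$ satisfy
\[
\|f\|_p\le C_{p,\e}\de^{-\e}\Big(\sum_\theta\|f_\theta\|_p^b\Big)^{1/b}.
\]
\end{theorem}

The case $p=2D_n$, $b=2$ is the theorem of Bourgain, Demeter, and Guth
\cite{BDG}; see also \cite{GLYZ}. We do not assume it. The argument that proves
Theorem~\ref{main} also proves Theorem~\ref{dec} when its exponents are changed.

Let $\mathbb S^n(\de)$ be the least constant that can replace $C_\e\de^{-\e}$ in
Theorem~\ref{main}, and let $\mathbb D^n_p(\de)$ be the least constant that can
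replace $C_{p,\e}\de^{-\e}$ in Theorem~\ref{dec}. Both are at most $\de^{-1}$.

Consecutive dimensions are linked by a Kakeya-type estimate for planks. Write
$\g=\g_n$, and for $y\in\R^n$ put
\[
P_y(t)=y\cdot\g'(t),\qquad |y|_I=\max_{t\in I}|P_y(t)|.
\]
This is a norm, and $\{|y|_I\le\rho\}$ is a plank of dimensions about
$\rho\times\rho|I|^{-1}\times\cdots\times\rho|I|^{1-n}$. We call a function
$G:\R^n\to[0,\infty)$ \emph{$(I,\rho)$-constant} if
\[
G(x+y)\le\big(1+|y|_I/\rho\big)^{n+1}G(x)\qquad\text{for all }x,y\in\R^n.
\]
Fix a probability density $\phi$ on $\R$ that is comparable to $(1+|t|)^{-n-3}$
and has $\supp\widehat\phi\subset[-1,1]$. (Convolve $(1+|t|)^{-n-3}$ with a
nonnegative band-limited Schwartz function.) Let
\[
E_\rho u(x)=\int_\R u(x-\rho te_1)\phi(t)\,dt
\]
be the average at scale $\rho$ in the first variable.

\begin{definition}
Let $n\ge2$. A pair $(q,a)$ is \emph{admissible} if either
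\begin{enumerate}[label=(\roman*)]
\item $1\le q\le p_{n-1}$ and $a=q$, or
\item $2D_{n-1}\le q<\infty$ and $q/a=q-D_{n-1}$.
\end{enumerate}
We say that \emph{the plank estimate holds in $\R^n$} if the following is true
for every admissible pair, every $L\ge1$, and every $\e>0$. Whenever $\rho>0$
and, for each $\tau\in\I(\si)$, the function $G_\tau\in L^q(\R^n)$ is
$(\tau,\rho)$-constant,
\begin{equation}\label{plank}
\Big\|\sum_\tau G_\tau\Big\|_q\le C\Big\|\sum_\tau E_{L\rho}G_\tau\Big\|_q
+C_{L,\e}\,\si^{-\e}\Big(\sum_\tau\|G_\tau\|_q^a\Big)^{1/a}.
\end{equation}
Here $C$ is independent of $L$ and $\e$, and both constants are independent of
$\si$ and $\rho$.
\end{definition}

Constants may always depend on $n$ and on the Lebesgue exponents. The exception
is that they are uniform over $2\le p\le p_n$ in Theorem~\ref{main} and over
$1\le q\le p_{n-1}$ in case (i). We write $A\lesssim B$ for $A\le CB$, we write
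$A\sim B$ for $A\lesssim B\lesssim A$, and subscripts record any further
dependence.

For $n=1$ both theorems follow at once from the Hausdorff--Young inequality,
Lemma~\ref{HY} below. The next two propositions then prove them in every
dimension.

\begin{proposition}\label{decplank}
Let $n\ge2$. If Theorem~\ref{dec} holds in $\R^{n-1}$, then the plank estimate
holds in $\R^n$.
\end{proposition}

\begin{proposition}\label{plankmain}
Let $n\ge2$. If the plank estimate holds in $\R^n$, then Theorems~\ref{main}
and~\ref{dec} hold in $\R^n$.
\end{proposition}

We describe the geometry in \S\ref{geo}, and we discuss a model case and the
sources of the argument in \S\ref{model}. Section~\ref{prelim} contains standard
preliminaries. Propositions~\ref{decplank} and~\ref{plankmain} are proved in
\S\ref{secplank} and \S\ref{secmain}.

\subsection{The geometry of blocks and planks}\label{geo}

The map $y\mapsto P_y$ identifies $\R^n$ with the polynomials of degree less than
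$n$, and $P_{e_1}=1$. Let $|\xi|_I^*=\max\{|\xi\cdot y|:|y|_I\le1\}$ be the dual
norm. We use four facts.

\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} We have $|e_1|_I=1$, and $|y|_I\le|y|_J\lesssim|y|$ for
$I\subset J$. Dually, $|\xi_1|\le|\xi|_I^*$ and
$|\xi|\lesssim|\xi|_J^*\le|\xi|_I^*$. Also $|\g(t)-\g(t')|_I^*\le|t-t'|$ for
$t,t'\in I$.

\item\label{G2} Equivalence of norms on polynomials gives
$\max_I|P_y^{(j)}|\lesssim|I|^{-j}|y|_I$. Hence
\[
|\xi-\g(t_I)|_I^*\lesssim|I|\qquad\text{for all }\xi\in\M^n(I).
\]
Since $\g',\ldots,\g^{(n)}$ have constant nonzero determinant, $\M^n(I)$ contains
the $c|I|^n$-neighborhood of $\g(I)$ for some $c=c(n)>0$.

\item\label{G3} Write $y=P_y(t_I)e_1+y'$. Then $P_{y'}=P_y-P_y(t_I)$, so
$|y'|_I\lesssim|I|\,|y|$. Since $(\xi-\xi_1\g'(t_I))\cdot y=\xi\cdot y'$, it
follows that
\[
|\xi-\xi_1\g'(t_I)|\lesssim|I|\,|\xi|_I^*.
\]

\item\label{G4} (Rescaling.) Define the linear map $A_J$ by
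$P_{A_Jy}(t)=P_y(t_J+|J|t)$, and for $I\subset J$ let $I'=(I-t_J)/|J|$. Then
$A_Je_1=e_1$ and $|A_Jy|_{I'}=|y|_I$. So the substitution
$u\mapsto u\circ A_J^{-1}$ commutes with $E_\rho$, preserves the frequency
coordinate $\xi_1$, and replaces the two norms attached to $I$ by those attached
to $I'$. Integrating $A_J^T\g'(t)=\g'(t_J+|J|t)$ shows that the affine map
$\xi\mapsto|J|^{-1}A_J^{-T}(\xi-\g(t_J))$ sends $\g(t_J+|J|t)$ to $\g(t)$. It
therefore sends $\M^n(I)$ onto $\M^n(I')$. Consequently $f_J$ obeys the
inequalities of Theorems~\ref{main} and~\ref{dec}, with sums over
$\theta\subset J$ and with constants $\mathbb S^n(\de/|J|)$ and
$\mathbb D^n_p(\de/|J|)$.
\end{enumerate}

\subsection{A model case and the sources of the argument}\label{model}

This subsection is informal, and the proofs do not rely on it. Take $n=3$ and
$p=p_3=7$, and fix one intermediate scale $\si$, a small power of $\de$. For
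three separated arcs, the Hausdorff--Young inequality on balls of radius
$\si^{-1}$ gives
\[
\int|f_{I_1}f_{I_2}f_{I_3}|^{7/3}\lesssim
\int\Big(\sum_{\tau\in\I(\si)}|f_\tau|^{7/4}\Big)^4 .
\]
Each $|f_\tau|$ is roughly constant on the planks $\{|y|_\tau\le\si^{-1}\}$ and
their translates, and $4=p_2$, so \eqref{plank} applies. Its last term
contributes $\sum_\tau\int|f_\tau|^7$, which rescales to a smaller instance of
the theorem. In its first term, concavity moves the average inside the power
$7/8$ of $|f_\tau|^2$. Because $f_\tau$ has Fourier support near the curve,
averaging $|f_\tau|^2$ in $x_1$ makes it constant on planks that are $L$ times
larger in \emph{every} direction. Thus \eqref{plank} applies again, with the same
intervals $\tau$. When the planks reach width $\de^{-1}$, orthogonality bounds
what is left by $\si^{-O(1)}\int(Sf)^7$, which is an affordable loss. Running the
same steps with $\int(\sum_\tau|f_\tau|^{4/3})^9$ gives $L^{12}$ decoupling.

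The closest earlier work is \cite{Mal,GM}. From it we take the plan of combining
a local multilinear estimate with a high-low decomposition whose high part lies
near a cone, and with it the role of the identity $p_n=n+p_{n-1}$. The high-low
method comes from \cite{GSW,GWZ,GMW}, and the broad-narrow reduction from
\cite{BG}. Applying Hausdorff--Young to an $n$-fold product is classical in
restriction theory for curves; see \cite{Dru}. Sums of powers other than squares
also appear in \cite{GMO}.

Lemma~\ref{cone} is a form of refined decoupling, which originates in
\cite{GIOW}. See \cite{GGGHMW,MO} for cones and \cite{CLPY} for a weighted
formulation for the moment curve. Its proof is the approximation of a cone by
cylinders due to Pramanik and Seeger \cite{PS}, also used in \cite{BD}. Refined
decoupling is combined with the high-low method to prove a different Kakeya-type
estimate in \cite{GOS}.

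What appears to be new here is the iteration in \S\ref{secmain}, in which $\si$
and the power $s$ stay fixed while the planks grow, and its use to reduce both
theorems to decoupling in one dimension less.

\section{Preliminaries for the proofs of Propositions~\ref{decplank}
and~\ref{plankmain}}\label{prelim}

\subsection{Weights and locally constant functions}

Let $w_{I,\rho}$ be the multiple of $(1+|y|_I/\rho)^{-n-1}$ with integral $1$.

\begin{lemma}\label{wt}
Let $u\ge0$ be a bounded function on $\R^n$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The function $(u*w_{I,\rho})^\alpha$ is $(I,\rho)$-constant for
$0<\alpha\le1$.
\item If $G$ is $(I,\rho)$-constant, then $E_\rho G\sim G$.
\item If $|\xi|_I^*\lesssim\rho^{-1}$ on $\supp\widehat u$, then
$u\lesssim u*w_{I,\rho}$.
\item If $\rho\le\rho'$, then $w_{I,\rho}*w_{I,\rho'}\lesssim w_{I,\rho'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
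The triangle inequality shows that $w_{I,\rho}$ is $(I,\rho)$-constant, and (a)
follows. Part (b) holds because $|e_1|_I=1$ and
$\int(1+|t|)^{n+1}\phi(t)\,dt<\infty$.

For (c) and (d), use \ref{G4} and a dilation to assume that $I=[0,1]$, with
$\rho=1$ in (c) and $\rho'=1$ in (d). In (c) we have $u=u*\psi$ for a fixed
Schwartz function $\psi$, and $|\psi|\lesssim w_{I,1}$. The bound in (d) is clear
at points $|x|\le1$. For $|x|>1$, consider $\int w_{I,\rho}(y)w_{I,1}(x-y)\,dy$.
If $|y|\le|x|/2$, the second factor is $\lesssim w_{I,1}(x)$. If $|y|>|x|/2$, the
first factor is $\lesssim\rho|x|^{-n-1}\lesssim w_{I,1}(x)$. In each case the
other factor has integral $1$.
\end{proof}

We also fix a Schwartz function $\Phi\ge0$ on $\R^n$ with $\Phi\ge1$ on the unit
ball and $\supp\widehat\Phi\subset\{|\xi|^*_{[0,1]}\le1\}$.

\subsection{The Hausdorff--Young inequality}

The following standard inequality (compare \cite{TVV}) also supplies the base
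case $n=1$, with $s=2$ for Theorem~\ref{main} and $s=b=p'$ for Theorem~\ref{dec}.

\begin{lemma}\label{HY}
Let $1\le s\le2$ and $\frac1s+\frac1{s'}=1$. Suppose that finitely many Schwartz
functions $u_i$ have Fourier supports in balls $B_i$, and that no point lies in
more than $A$ of the doubled balls $2B_i$. Then
\[
\Big\|\sum_iu_i\Big\|_{s'}\lesssim_A\Big(\sum_i\|u_i\|_{s'}^s\Big)^{1/s}.
\]
\end{lemma}

\begin{proof}
Let $\widehat{\psi_i}$ be a standard bump function equal to $1$ on $B_i$ and
supported in $2B_i$. The operator $(v_i)\mapsto\sum_iv_i*\psi_i$ is bounded from
$\ell^1(L^\infty)$ to $L^\infty$, since $\|\psi_i\|_1\lesssim1$. It is bounded
from $\ell^2(L^2)$ to $L^2$ by Plancherel's theorem. By the Riesz--Thorin theorem
for mixed norms, it is bounded from $\ell^s(L^{s'})$ to $L^{s'}$. Take $v_i=u_i$.
\end{proof}

\section{Proof of Proposition~\ref{decplank}}\label{secplank}

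Throughout this section we assume Theorem~\ref{dec} in $\R^{n-1}$. The high
frequencies of $\sum_\tau G_\tau$ lie near the cone generated by $\g'$. We will
cut this cone into thin slices and use the following lemma on each slice.

\begin{lemma}[Weighted decoupling for a slice of the cone]\label{cone}
Let $r\ge2D_{n-1}$, $L\ge1$, and $\e>0$. There is $\ka=\ka(n,r,L,\e)\in(0,1)$
with the following property. Let $r-p_{n-1}\le m\le r$ and $|\lambda|\ge1/L$. For
each $\tau$ in a subset of $\I(\si)$, let $h_\tau$ be a bounded function with
\[
\supp\widehat{h_\tau}\subset\{\xi:\ |\xi|_\tau^*\le1,\ |\xi_1-\lambda|\le\ka\},
\]
and let $W_\tau=E_{1/\ka}V_\tau$, where $V_\tau$ is positive and
$(\tau,1)$-constant. Then
\[
\int_{\R^n}\frac{|\sum_\tau h_\tau|^r}{(\sum_\tau W_\tau)^m}
\lesssim_{L,\e}\si^{-\e}\sum_\tau\int_{\R^n}\frac{|h_\tau|^r}{W_\tau^m}.
\]
\end{lemma}

We first deduce the proposition from the lemma.

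\begin{proof}[Proof of Proposition~\ref{decplank}]
By a dilation we may take $\rho=1$. Discard the $G_\tau$ that vanish identically.
The others are positive, and they are bounded because they are
$(\tau,1)$-constant and belong to $L^q$. The convolution of $G_\tau$ with
$|\det A_\tau|\,\Phi\circ A_\tau$ is comparable to $G_\tau$ and is again
$(\tau,1)$-constant. Replacing $G_\tau$ by this convolution, we may assume that
\[
\supp\widehat{G_\tau}\subset\{|\xi|_\tau^*\le1\}\subset\{|\xi_1|\le1\}.
\]
Write $G=\sum_\tau G_\tau$. Let $r=n^2$ in case (i) and $r=q$ in case (ii), and
take $\ka$ from Lemma~\ref{cone}.

Fix $\chi_0\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. Choose smooth functions
$\chi_1,\ldots,\chi_N$, depending only on $L$ and $\ka$, such that
\[
\chi_0(L\xi_1)+\sum_{i=1}^N\chi_i(\xi_1)=1\qquad\text{for }|\xi_1|\le2
\]
and each $\chi_i$ with $i\ge1$ is supported in an interval
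$[\lambda_i-\ka,\lambda_i+\ka]$ with $|\lambda_i|\ge1/L$. These multipliers split
$G$ into a low part and $N$ high parts. Since $|\chi_0^\vee|\lesssim\phi$, the
low part is $\lesssim E_LG$ pointwise, with a constant independent of $L$ and
$\e$. It suffices to show that each high part $h$ satisfies
\begin{equation}\label{high}
\|h\|_q\le\frac1{2N}\|G\|_q
+C_{L,\e}\,\si^{-\e}\Big(\sum_\tau\|G_\tau\|_q^a\Big)^{1/a},
\end{equation}
since we can then sum and absorb $\frac12\|G\|_q$ into the left side of
\eqref{plank}.

Write $h=\sum_\tau h_\tau$, where
$\widehat{h_\tau}(\xi)=\chi_i(\xi_1)\widehat{G_\tau}(\xi)$. These functions have
the Fourier supports required in Lemma~\ref{cone}. As $\chi_i^\vee$ is a Schwartz
function,
\begin{equation}\label{dom}
|h_\tau|\lesssim_{L,\e}E_{1/\ka}G_\tau.
\end{equation}

\smallskip
\noindent\emph{Case} (i). Use Lemma~\ref{cone} with $m=r-q\ge r-p_{n-1}$ and
$V_\tau=G_\tau$, and put $W=\sum_\tau W_\tau=E_{1/\ka}G$. By \eqref{dom},
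\[
\int\frac{|h|^r}{W^m}\lesssim_{L,\e}\si^{-\e}\sum_\tau\int W_\tau^q
\le\si^{-\e}\sum_\tau\|G_\tau\|_q^q .
\]
Considering separately the points where $|h|\le W/(2N)$ and where $|h|>W/(2N)$,
we see that
\[
|h|^q\le(2N)^{-q}W^q+(2N)^m\frac{|h|^r}{W^m}.
\]
Integrating and using $\|W\|_q\le\|G\|_q$ gives \eqref{high}.

\smallskip
\noindent\emph{Case} (ii). Use Lemma~\ref{cone} with $m=q-p_{n-1}=q/a-1$ and the
constant weights $V_\tau=W_\tau=\|G_\tau\|_q^a$. By \eqref{dom} we have
$\|h_\tau\|_q\lesssim_{L,\e}\|G_\tau\|_q$. Since $q-am=a$,
\[
\|h\|_q^q\lesssim_{L,\e}\si^{-\e}\Big(\sum_\tau\|G_\tau\|_q^a\Big)^m
\sum_\tau\|G_\tau\|_q^{q-am}
=\si^{-\e}\Big(\sum_\tau\|G_\tau\|_q^a\Big)^{q/a}.
\]
This also gives \eqref{high}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{cone}]
Let $H$ be a large power of $2$, to be chosen last. Put $\ka=c_0L^{-1}H^{-n}$,
where $c_0\in(0,1)$ is small depending only on $n$. For $|J|\ge\si$ write
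\[
h_J=\sum_{\tau\subset J}h_\tau,\qquad W_J=\sum_{\tau\subset J}W_\tau,\qquad
X_J=\int\frac{|h_J|^r}{W_J^m},
\]
omitting the intervals that contain none of the given $\tau$. We claim that
\begin{equation}\label{step}
X_J\lesssim\mathbb D^{n-1}_r(1/H)^r\sum_{I\subset J,\ |I|=|J|/H}X_I
\qquad\text{whenever }|J|\ge\si/\ka,
\end{equation}
with a constant independent of $H$ and $L$.

The hypotheses are invariant under the rescaling \ref{G4}, so we may assume that
$J=[0,1]$ and $\si\le\ka$. Then \ref{G3} has two consequences. First,
$\widehat{h_\tau}$ is supported within $O(\ka)$ of the point $\lambda\g'(t_\tau)$.
Second, every $y$ can be written as $\alpha e_1+y'$ with $|\alpha|\lesssim|y|$
and $|y'|_\tau\lesssim\ka|y|$. The function $W_\tau$ is $(\tau,1)$-constant, and
the decay of $\phi$ gives
$W_\tau(x+\alpha e_1)\lesssim(1+\ka|\alpha|)^{n+3}W_\tau(x)$. Therefore
\begin{equation}\label{slow}
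W_\tau(x+y)\lesssim(1+\ka|y|)^{2n+4}W_\tau(x),
\end{equation}
and the same bound holds for each $W_I$ and for $W_J$.

For $z\in\R^n$ let $\Phi_z(x)=\Phi(\ka(x-z))$. Fix $x_1$, and regard $h_I\Phi_z$
as a Schwartz function of $(x_2,\ldots,x_n)$. Its Fourier support lies within
$O(\ka)$ of
\[
\{\lambda(2t,3t^2,\ldots,nt^{n-1}):t\in I\}.
\]
Dividing $\xi_j$ by $j\lambda$ moves this support to within $O(L\ka)$ of
$\g_{n-1}(I)$. By \ref{G2}, it then lies in $\M^{n-1}(I)$ if $c_0$ is small
enough. So decoupling in $\R^{n-1}$ applies. Its exponent $b$ satisfies
$r/b=r-D_{n-1}\le m+1$. Writing $Y_I=\int|h_I\Phi_z|^r\,dx_2\cdots dx_n$, and
similarly $Y_J$, we obtain
\[
Y_J\le\mathbb D^{n-1}_r(1/H)^r\Big(\sum_IY_I^{\frac1{m+1}}\Big)^{m+1}
\le\mathbb D^{n-1}_r(1/H)^r\,W_J(z)^m\sum_I\frac{Y_I}{W_I(z)^m}.
\]
The last step is H\"older's inequality, with $W_J(z)=\sum_IW_I(z)$. Divide by
$W_J(z)^m$ and integrate in $x_1$ and $z$. By \eqref{slow},
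\[
\ka^n\int W(z)^{-m}\Phi_z(x)^r\,dz\sim W(x)^{-m}
\qquad\text{for }W=W_I\text{ and }W=W_J,
\]
and \eqref{step} follows.

By Theorem~\ref{dec} in $\R^{n-1}$, we can choose $H$ so large that the whole
constant in \eqref{step} is at most $H^\e$. Starting from $[0,1]$, apply
\eqref{step} until the intervals have length less than $\si/\ka$. Their length is
still at least $\si$, because $\ka\le1/H$. Hence the accumulated constant is at
most $\si^{-\e}$. Each final interval $J$ contains at most $1/\ka$ intervals
$\tau$, and $W_J\ge W_\tau$ for each of them. So
$X_J\le\ka^{-r}\sum_{\tau\subset J}X_\tau$, which completes the proof.
\end{proof}

\section{Proof of Proposition~\ref{plankmain}}\label{secmain}

Assume the plank estimate in $\R^n$. We treat the two theorems together, using
the following exponents.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|c|c|c|c|c}
 & \text{range of }p & s & q=p/s & a & b=sa\\ \hline
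\text{Theorem \ref{main}} & 2\le p\le p_n & p_n/p_{n-1} & p\,p_{n-1}/p_n & q & p\\
\text{Theorem \ref{dec}} & p\ge2D_n & p/(p-n) & p-n & q/(q-D_{n-1}) & p/(p-D_n)
\end{array}
\]
In the first row $ns'=p_n$, because $p_n=p_{n-1}+n$. Also $s\le2$, because
$p_{n-1}\ge n$. In the second row $ns'=p\ge2n$ and $q\ge n^2\ge2D_{n-1}$. Thus in
both rows
\begin{equation}\label{exps}
1<s\le2,\qquad p\le ns',\qquad b\le p,\qquad (q,a)\text{ is admissible}.
\end{equation}

Fix a $\de$-family and a dyadic scale $\si\ge\de$. For $\tau\in\I(\si)$ and
$\rho>0$, define
\[
U_{\tau,\rho}=|f_\tau|^2*w_{\tau,\rho},\qquad
\mathcal N(\rho)=\Big\|\sum_{\tau\in\I(\si)}U_{\tau,\rho}^{s/2}\Big\|_q.
\]
Let $K$ be a power of $2$. We call $I_1,\ldots,I_n\in\I(1/K)$ \emph{separated} if
their mutual distances are at least $1/K$. We need two lemmas, which are proved
in \S\ref{lemmas}.

\begin{lemma}[Multilinear lemma]\label{multi}
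If $\si\le1/K$ and $I_1,\ldots,I_n$ are separated, then
\[
\Big\|\prod_{j=1}^n|f_{I_j}|^{1/n}\Big\|_p\lesssim_K\mathcal N(\si^{-1})^{1/s}.
\]
\end{lemma}

\begin{lemma}[Low lemma]\label{low}
For each $\tau\in\I(\si)$,
\begin{enumerate}[label=\textup{(\alph*)}]
\item $E_{\rho'}U_{\tau,\rho}\lesssim U_{\tau,\rho'}$ whenever
$\rho\le\rho'\le\de^{-1}$;
\item $\|U_{\tau,1/\de}\|_{p/2}\lesssim\|Sf\|_p^2$.
\end{enumerate}
\end{lemma}

\subsection{Bounding the broad part}

\begin{proposition}\label{broad}
If $\de\le\si\le1/K$ and $I_1,\ldots,I_n$ are separated, then for every $\e>0$,
\[
\Big\|\prod_{j=1}^n|f_{I_j}|^{1/n}\Big\|_p\lesssim_{K,\e}\de^{-\e}
\bigg[\Big(\sum_{\tau\in\I(\si)}\|f_\tau\|_p^b\Big)^{1/b}
+\si^{-1}\|Sf\|_p\bigg].
\]
\end{proposition}

\begin{proof}
Put $B=(\sum_\tau\|f_\tau\|_p^b)^{1/b}$, and let $L$ be a large power of $2$.
Given a dyadic $\rho$ with $\si^{-1}\le\rho<\de^{-1}$, let
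$\rho'=\min(L\rho,\de^{-1})$. The function $G_\tau=U_{\tau,\rho}^{s/2}$ is
$(\tau,\rho)$-constant by Lemma~\ref{wt}(a). Young's inequality gives
\[
\|G_\tau\|_q=\|U_{\tau,\rho}\|_{p/2}^{s/2}\le\|f_\tau\|_p^s.
\]
Since $s\le2$, Jensen's inequality and Lemma~\ref{low}(a) give
\[
E_{\rho'}G_\tau\le(E_{\rho'}U_{\tau,\rho})^{s/2}\lesssim U_{\tau,\rho'}^{s/2}.
\]
Apply \eqref{plank} with $\rho'/\rho\in\{2,4,\ldots,L\}$ in place of $L$. As
$sa=b$, the result is
\[
\mathcal N(\rho)\le C_1\,\mathcal N(\rho')+C_{L,\e}\,\si^{-\e}B^s,
\]
where $C_1\ge2$ is independent of $L$.

Choose $L$ with $L^\e\ge C_1$. We pass from $\rho=\si^{-1}$ to $\rho=\de^{-1}$ in
at most $1+\log_L\de^{-1}$ steps, so
\[
\mathcal N(\si^{-1})\lesssim_\e\de^{-2\e}\big[B^s+\mathcal N(\de^{-1})\big].
\]
By the triangle inequality in $L^q$ and Lemma~\ref{low}(b),
\[
\mathcal N(\de^{-1})\le\sum_\tau\|U_{\tau,1/\de}\|_{p/2}^{s/2}
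\lesssim\si^{-1}\|Sf\|_p^s.
\]
Take $s$th roots, apply Lemma~\ref{multi}, and rename $\e$.
\end{proof}

\subsection{A multi-scale inequality implying Proposition~\ref{plankmain}}

\begin{proof}[Proof of Proposition~\ref{plankmain}]
For $\de\le1/K$ we have the pointwise broad-narrow inequality
\begin{equation}\label{bn}
|f|\le2n\max_{I\in\I(1/K)}|f_I|
+K^2\max_{I_1,\ldots,I_n\text{ separated}}\ \prod_{j=1}^n|f_{I_j}|^{1/n}.
\end{equation}
To see this, fix $x$, let $M=\max_I|f_I(x)|$, and call $I$ significant if
$|f_I(x)|\ge M/K$. If there are at most $2n-2$ significant intervals, then
$|f(x)|\le2nM$. Otherwise, list $2n-1$ of them from left to right and take every
other one. These $n$ intervals are separated, and
$|f(x)|\le KM\le K^2\prod_j|f_{I_j}(x)|^{1/n}$.

For Theorem~\ref{main}, set $\mathbb A=\mathbb S^n$ and $F=\|Sf\|_p$. For
Theorem~\ref{dec}, set $\mathbb A=\mathbb D^n_p$ and
$F=(\sum_\theta\|f_\theta\|_p^b)^{1/b}$. In both cases, for every dyadic
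$\si\ge\de$,
\begin{equation}\label{resc}
\|Sf\|_p\le F,\qquad
\Big(\sum_{J\in\I(\si)}\|f_J\|_p^b\Big)^{1/b}\le\mathbb A(\de/\si)F.
\end{equation}
For Theorem~\ref{dec}, the first bound is Minkowski's inequality with
$b\le2\le p$, and the second is \ref{G4}. For Theorem~\ref{main}, the first bound
is trivial. The second follows from \ref{G4} and
$\sum_J(\sum_{\theta\subset J}|f_\theta|^2)^{p/2}\le(Sf)^p$.

Take $L^p$ norms in \eqref{bn}. Since $b\le p$, we have
$\|\max_I|f_I|\|_p\le(\sum_I\|f_I\|_p^b)^{1/b}$. There are at most $K^n$
separated tuples, so Proposition~\ref{broad} and \eqref{resc} yield
\begin{equation}\label{rec}
\mathbb A(\de)\le2n\,\mathbb A(K\de)
+C_{K,\e}\,\de^{-\e}\big[\mathbb A(\de/\si)+\si^{-1}\big]
\qquad\text{for }\de\le\si\le1/K.
\end{equation}

Let $\eta\in[0,1]$ be the infimum of the numbers $\beta\ge0$ for which
$\de^\beta\mathbb A(\de)$ is bounded. We must show that $\eta=0$. Suppose that
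$\eta>0$, and set $\e=\eta^2/8$ and $\eta'=\eta-\eta^2/4>0$. Fix $K$ with
$2nK^{-\eta'}\le\frac12$. For small $\de$, use \eqref{rec} with a dyadic
$\si\sim\de^{\eta/2}$. Then
\[
\de^{-\e}\big[\mathbb A(\de/\si)+\si^{-1}\big]
\lesssim_\eta\de^{-\e-(1-\eta/2)(\eta+\e)}+\de^{-\e-\eta/2}
\le2\de^{-\eta'}.
\]
Hence, for all sufficiently small $\de$,
\[
\de^{\eta'}\mathbb A(\de)\le\tfrac12(K\de)^{\eta'}\mathbb A(K\de)+C_\eta.
\]
By iteration, $\de^{\eta'}\mathbb A(\de)$ is bounded. This contradicts
$\eta'<\eta$.
\end{proof}

\subsection{Proofs of the two lemmas}\label{lemmas}

\begin{proof}[Proof of Lemma~\ref{multi}]
Write $U_\tau=U_{\tau,1/\si}$ and $G=\sum_\tau U_\tau^{s/2}$. Fix $z\in\R^n$, let
$\Phi_z(x)=\Phi(\si(x-z))$, and expand
\[
\Phi_z\prod_jf_{I_j}
=\sum_{\tau_1\subset I_1,\ldots,\tau_n\subset I_n}\Phi_z\prod_jf_{\tau_j}.
\]
Note that $\supp\widehat{f_\tau}\subset\M^n(\tau)$. By \ref{G1} and \ref{G2},
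each summand has Fourier support in a ball of radius $O(\si)$ centered at
$\sum_j\g(t_{\tau_j})$.

We check that these centers are $\gtrsim_K\si$ apart. Order the $I_j$ from left
to right. For $t_j,t_j'\in I_j$,
\[
\sum_j\big(\g(t_j)-\g(t_j')\big)=\sum_j(t_j-t_j')v_j,
\]
where $v_j$ is an average of $\g'$ over points of $I_j$. By multilinearity,
$\det(v_1,\ldots,v_n)$ is an average of Vandermonde determinants
$n!\prod_{i<j}(u_j-u_i)$ with $u_j\in I_j$. It is therefore $\gtrsim_K1$. Since
$|v_j|\lesssim1$, the displayed vector has length
$\gtrsim_K\max_j|t_j-t_j'|$, as required. Thus Lemma~\ref{HY} applies with
$A\lesssim_K1$.

By \ref{G2}, we have $|\xi|_\tau^*\lesssim\si$ on the Fourier support of
$|f_\tau|^2$. Parts (c) and (a) of Lemma~\ref{wt} give
\[
|f_\tau(x)|^2\lesssim U_\tau(x)\lesssim(1+\si|x-z|)^{n+1}U_\tau(z).
\]
It follows that
$\|\Phi_z\prod_jf_{\tau_j}\|_{s'}\lesssim\si^{-n/s'}\prod_jU_{\tau_j}(z)^{1/2}$.
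By Lemma~\ref{HY},
\[
\Big\|\Phi_z\prod_jf_{I_j}\Big\|_{s'}
\lesssim_K\si^{-n/s'}\prod_j\Big(\sum_{\tau\subset I_j}U_\tau(z)^{s/2}\Big)^{1/s}
\le\si^{-n/s'}G(z)^{n/s}.
\]
Since $p/n\le s'$ by \eqref{exps}, H\"older's inequality now gives
\[
\si^n\int_{B(z,1/\si)}\prod_j|f_{I_j}|^{p/n}\lesssim_KG(z)^{p/s}=G(z)^q.
\]
Integrate in $z$ and take $p$th roots.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{low}]
Expand $|f_\tau|^2=\sum_{\theta,\theta'\subset\tau}f_\theta\overline{f_{\theta'}}$.
By \ref{G1} and \ref{G2}, each $\xi$ in the Fourier support of
$f_\theta\overline{f_{\theta'}}$ has the form
$\g(t_\theta)-\g(t_{\theta'})+\zeta$ with $|\zeta|_\tau^*\lesssim\de$. Hence
\begin{equation}\label{freq}
\xi_1=t_\theta-t_{\theta'}+O(\de),\qquad
|\xi|_\tau^*\le|t_\theta-t_{\theta'}|+O(\de)\le|\xi_1|+O(\de).
\end{equation}

(a) The multiplier of $E_{\rho'}$ is supported in $|\xi_1|\le1/\rho'$, and
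$\de\le1/\rho'$. By \eqref{freq}, we therefore have $|\xi|_\tau^*\lesssim1/\rho'$
on the Fourier support of $E_{\rho'}|f_\tau|^2$. Parts (c), (a), and (b) of
Lemma~\ref{wt} give
\[
E_{\rho'}|f_\tau|^2\lesssim\big(E_{\rho'}|f_\tau|^2\big)*w_{\tau,\rho'}
=E_{\rho'}U_{\tau,\rho'}\lesssim U_{\tau,\rho'}.
\]
Convolve both sides with $w_{\tau,\rho}$ and use Lemma~\ref{wt}(d).

(b) By \eqref{freq}, $E_{1/\de}(f_\theta\overline{f_{\theta'}})$ vanishes unless
$|t_\theta-t_{\theta'}|\lesssim\de$. The inequality
$2|f_\theta f_{\theta'}|\le|f_\theta|^2+|f_{\theta'}|^2$ then gives
$E_{1/\de}|f_\tau|^2\lesssim E_{1/\de}[(Sf)^2]$. By Lemma~\ref{wt}(b),
\[
U_{\tau,1/\de}\sim E_{1/\de}U_{\tau,1/\de}
\lesssim E_{1/\de}[(Sf)^2]*w_{\tau,1/\de}.
\]
Both averages are contractions on $L^{p/2}$, which proves (b).
\end{proof}

\end{document}
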